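\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\bZ}{\overline Z}

\begin{document}

\title{Positive harmonic functions on $p$-adic algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a linear algebraic group over $\Qp$ act on a graph with compact open stabilizers and finitely many orbits. We determine all minimal positive harmonic functions and eigenfunctions of every invariant irreducible random walk of finite range. Nothing is assumed about the structure of the group, the drift or the isotropy of the walk. The minimal functions are the Poisson kernels of finitely many homogeneous affine spaces, which are selected by an explicit condition on the Lie algebra.

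\emph{Key words:} Random walk, Martin boundary, $p$-adic algebraic group, periods, stationary Radon measure
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Every positive harmonic function of an irreducible random walk of finite range is, in a unique way, an integral of minimal ones. To list the minimal functions is a basic problem of potential theory on groups. On Abelian and nilpotent groups they are exponentials \cite{CD,Ma66}. On semisimple groups they are Poisson kernels \cite{Ka,Fu}; for local fields and buildings see \cite{GJT,RT}. Between these extremes the answer is known for particular families: the real affine group \cite{El}, certain solvable Lie groups \cite{Ra,DHU,BSW} and, in the totally disconnected setting, trees \cite{PW} and semi-isotropic walks on horocyclic products of two trees \cite{BW}. The bounded harmonic functions on horocyclic products of several trees are described in \cite{BNW}. To our knowledge the problem has remained open for general $p$-adic algebraic groups, where a torus of higher rank acts on a non-commutative unipotent radical.

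We solve it here for all linear algebraic groups over $\Qp$ (Theorems \ref{thm-periods}, \ref{thm-kernel} and \ref{thm-minimal}). The main difficulty arises when some weights of the torus vanish on the drift, as they all do at the spectral radius. For the affine group this is the centered case, where harmonic functions come from an infinite stationary Radon measure \cite{BE,BBE,Br}. In those works, and in dimension $d\geq2$ in \cite{ABP}, that measure is studied through recurrence and local contraction. In higher rank the relevant chains can be transient, several boundaries contribute at once, and the weights of a boundary no longer decide whether its Poisson kernel is minimal.

We begin by determining the periods of a minimal function. This method goes back to Margulis \cite{Ma66} and \'Elie \cite{El}, and was applied to the affine group of a tree by Brofferio \cite{Br}. Since our periods do not form a normal subgroup, we cannot factor them out and apply the Choquet--Deny theorem. We use instead the non-concentration of polynomials, an idea from the non-divergence theorems for unipotent flows \cite{Ma71,KT}. Uniqueness is then obtained without recurrence, by conditioning a last passage functional to stay bounded. This step uses a separation argument of the kind introduced by Lawler \cite{La}; compare \cite{DW} for walks in cones. We do not describe the non-minimal points of the Martin compactification.

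Section 1 introduces the objects, gives examples and states the result. Section 2 contains the probabilistic and algebraic tools, with the routine proofs deferred to the Appendix. In Section 3 we find the periods, construct the Poisson kernels, and decide which of them are minimal.

\section{Random walks on $p$-adic algebraic groups}

\subsection{The group and the walk}

Let $G$ be the group of $\Qp$-points of a linear algebraic group. Finite extensions of $\Qp$ are included, by restriction of scalars. Our hypotheses are the following.
\begin{itemize}
\item $G$ acts on a countable set $X$ with compact open stabilizers and finitely many orbits.
\item $P=(P(x,y))_{x,y\in X}$ is a non-negative, irreducible, $G$-invariant matrix with finitely many non-zero entries in each row.
\end{itemize}
A function is \emph{harmonic} if $Ph=h$. As $P$ need not be stochastic, positive eigenfunctions are covered. So is every irreducible walk on $G$ with a locally constant, compactly supported density: take for $X$ the quotient of $G$ by a small compact open subgroup.

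By \cite[Proposition 9.3]{BT}, $G$ has a cocompact algebraic subgroup
\[
S=T\ltimes N,\qquad T=(\Qp^*)^r,\quad N\text{ unipotent}.
\]
It satisfies the same hypotheses, and we only use $S$ from now on. Let $\fn$ be the Lie algebra of $N$. Define $a:S\to\ZZ^r$ by $a(tn)=(\log_p|t_i|)_i$. Its kernel $S^1=T^1\ltimes N$, where $T^1=(\Zp^*)^r$, is an increasing union of compact open subgroups. A weight (algebraic character) $\beta$ of $T$ is also regarded as a linear form on $\RR^r$, so that $|\beta(t)|=p^{\beta(a(t))}$.

Fix a set $F$ of representatives of the $S$-orbits and a point $x_0\in F$. Put $a(sf)=a(s)$ for $f\in F$.

\subsection{Exponentials and their drift}

A \emph{harmonic exponential} is a positive harmonic function $e$ such that $e(x_0)=1$ and $e(sx)=\chi(s)e(x)$ for a character $\chi$ of $S$. Necessarily $\chi=\exp\langle u,a(\cdot)\rangle$ with $u\in\RR^r$. Let $\Lambda(u)$ be the Perron eigenvalue of the finite matrix
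\[
\Big(\sum_{y\in Sf'}P(f,y)\exp\langle u,a(y)\rangle\Big)_{f,f'\in F}.
\]
The set $\cE$ of harmonic exponentials is in bijection with $\{\Lambda=1\}$. The \emph{drift} of $e$ is $v(e)=\nabla\log\Lambda(u)$. The function $\log\Lambda$ is proper and strictly convex (Lemma \ref{lem-walk}). Hence $e$ is determined by its drift, and $\cE$ is empty, a single point with zero drift, or a sphere of dimension $r-1$.

\subsection{Admissible subalgebras and Poisson kernels}

A $T$-invariant Lie subalgebra $\fm\subseteq\fn$ is \emph{contracting} if all weights of $\fn/\fm$ are negative at some common point of $\RR^r$. It is \emph{admissible} for $v\in\RR^r$ if, in addition, they all satisfy $\beta(v)\leq0$. We allow $\fm=\fn$. Put
\[
M=\exp\fm,\qquad Y=S/TM=N/M,
\]
with base point $o$. Let $dy$ be the $N$-invariant measure on $Y$, and let $J(s)$ be the factor by which $s\in S$ multiplies volumes.

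Let $e\in\cE$ have character $\chi$, and let $\fm$ be admissible for $v(e)$. A \emph{kernel of type} $(e,\fm)$ is a positive harmonic function $h$ such that
\begin{equation}\label{eq-kernel}
h(gx)=\chi(g)J(g)^{-1}h(x)\qquad\text{for all }g\in TM.
\end{equation}
Its translates are indexed by $Y$: we set $h_{so}(x)=\chi(s)J(s)^{-1}h(s^{-1}x)$.

\subsection{Primitive subalgebras}

Let $U=\bigoplus_\delta U_\delta$ be the enveloping algebra of $\fn$, graded by weights. A sequence of weights $(\gamma_1,\dots,\gamma_n)$ is an \emph{$\fm$-chain} if
\[
U_{\gamma_1-\gamma_2}\cdots U_{\gamma_{n-1}-\gamma_n}U_{\gamma_n}\not\subseteq U\fm .
\]
A weight is \emph{neutral} if it vanishes at $v$, and a chain is neutral if all its terms are. Let $\cK_n(\fm)$ be the convex cone generated by the neutral $\fm$-chains of length $n$.

An admissible $\fm$ is \emph{primitive} for $v$ if no admissible $\fm'\subsetneq\fm$ satisfies $\cK_n(\fm')=\cK_n(\fm)$ for all $n$. This depends on $v$ only through the signs of the weights of $\fn$ at $v$. Lemma \ref{lem-chains} reduces the comparison of the cones to a finite computation.

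\subsection{Examples}

\subsubsection{Generic drift}
If no non-zero weight of $\fn$ vanishes at $v$, all the cones are trivial. The only primitive subalgebra is $\bigoplus_{\beta(v)\geq0}\fn_\beta$.

\subsubsection{Commutative $N$}
Here $U/U\fm$ is the symmetric algebra of $\fn/\fm$. Primitive subalgebras correspond to the sets $\Sigma$ of neutral weights of $\fn$ that lie in an open half-space and contain all non-zero weights of $\fn$ in the cone they generate. The quotient $\fn/\fm$ is the sum of the $\fn_\beta$ with $\beta\in\Sigma$ or $\beta(v)<0$.

\subsubsection{Heisenberg algebras}
Let $v=0$ and $\fn=\langle x,y,z=[x,y]\rangle$, where $x$ and $y$ have independent weights $\alpha$ and $\beta$. Of the seven invariant subalgebras, only $\langle z\rangle$ is not primitive. For $G=\mathrm{SL}_3(\Qp)$ the other six give the Bruhat cells of the flag variety.

Now add a central vector $z'$ of weight $\alpha+\beta$. The quotients by $\langle y,z\rangle$ and by $\langle y,z'\rangle$ are isomorphic $T$-modules. Nevertheless $\langle y,z\rangle$ is primitive, the chain $(\alpha+\beta,\alpha)$ separating it from $\langle y\rangle$, whereas $\langle y,z'\rangle$ has the same cones as $\langle y\rangle$.

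\subsection{The minimal boundary}

The results of Section 3 give the following description.

\begin{thm*}
\leavevmode
\begin{enumerate}
\item For every $e\in\cE$ and every $\fm$ admissible for $v(e)$ there is, up to a scalar, exactly one kernel $h^{e,\fm}$ of type $(e,\fm)$.
\item Up to scalars, the minimal positive harmonic functions are exactly the
\[
h^{e,\fm}_y,\qquad e\in\cE,\quad \fm\text{ primitive for }v(e),\quad y\in N/\exp\fm,
\]
and no two of these are proportional.
\item Only finitely many subalgebras of $\fn$ are primitive for some $v$.
\end{enumerate}
\end{thm*}

In particular, when $\cE$ is a single point, the minimal Martin boundary is a finite disjoint union of $p$-adic affine spaces which, as an $S$-set, does not depend on $X$ or $P$.

The proof applies one estimate, Lemma \ref{lem-good}, in two ways. First, along the conditioned walk the translates of a minimal function define measures that concentrate, although they are invariant under the stabilizer of the current position. This forces many periods. Second, for a kernel these measures grow only like a power of the logarithm. This forces the conditioned walk to contract $Y$.

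\section{Preliminary results}

The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Conditioned walks}

For a positive harmonic $h$, let $Q^h$ be the law of the chain $(X_n)$ started at $x_0$ with transitions $P(x,y)h(y)/h(x)$. We use the following standard facts \cite{Dy,Wo}.
\begin{itemize}
\item Harnack's inequality: for $x,y\in X$ there is $C$ such that $h(sy)\leq Ch(sx)$ for all $s\in S$ and all $h$.
\item Each $h$ has a unique representing measure on the normalized minimal functions, and $Q^h$ is the corresponding mixture. The cone of non-negative harmonic functions is a lattice.
\item $Q^h$-almost surely, $h'(X_n)/h(X_n)$ tends to the Radon--Nikodym derivative of the representing measures, evaluated at the chosen minimal component. The limit is $0$ if these measures are singular.
\item A shift-invariant property that holds almost surely from one starting point does so from all. If $h$ is minimal, shift-invariant random variables are constant.
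\end{itemize}

Write $X_n=s_nf_n$ with $s_n\in S$, $f_n\in F$ and $s_0=1$. Given the path, we choose the lifts $s_n$ independently and uniformly. The increments $g_n=s_{n-1}^{-1}s_n$ lie in a fixed compact set. Let $\cF_n$ be the filtration of $(s_n,f_n)$, and put $Z_n=a(X_n)$.

When $e\in\cE$ is fixed we write $\PP=Q^e$, $v=v(e)$ and $\bZ_n=Z_n-Z_0-nv$. Under $\PP$, the law of $(g_n,f_n)$ given $\cF_{n-1}$ depends only on $f_{n-1}$. It is unchanged when $g_n$ is multiplied on the right by an element fixing $F$ pointwise.

\begin{lem}\label{lem-walk}
The function $\log\Lambda$ is proper and strictly convex. Under $\PP$, and from any starting point, the following hold.
\begin{enumerate}
\item $\bZ_n+\psi(f_n)$ is a martingale for some $\psi:F\to\RR^r$, and
\[
\PP\big(\max_{m\leq n}|\bZ_m|\geq t\big)\leq C\exp(-ct^2/n).
\]
\item $\bZ$ satisfies the invariance principle with non-degenerate covariance.
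\item If $\gamma\neq0$ is neutral and $t\geq1$, then $\PP(\max_{m\leq n}\gamma(\bZ_m)\leq t)\leq Ctn^{-3/8}$.
\end{enumerate}
\end{lem}

The proof is in the Appendix.

\subsection{Non-concentration}

Fix a compact open subgroup $B$ that fixes $F$ pointwise and is the product of $(1+p^j\Zp)^r$ and the exponential of a lattice in $\fn$. In these coordinates $B$ is a copy of $\Zp^d$ with its additive Haar measure. The matrix coefficients of an algebraic representation $\pi$ of $S$ become polynomials after multiplication by a common monomial of modulus one. Since $B$ is Zariski dense,
\begin{equation}\label{eq-span}
\operatorname{span}\pi(B)=\operatorname{span}\pi(S).
\end{equation}

\begin{lem}\label{lem-good}
Let $B^m$ act on a $\sigma$-finite measure space, preserving the measure $\omega$. Let $\varphi$ be a measurable map to a fixed finite-dimensional normed $\Qp$-space. Suppose that every map $b\mapsto\varphi(bz)$ is a polynomial of degree at most $D$, up to a scalar factor of modulus one. Then for $0<\rho\leq R$
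\[
\omega\Big\{z:|\varphi(z)|\leq\rho,\ \sup_b|\varphi(bz)|>R\Big\}\leq C(\rho/R)^\alpha\,\omega\{|\varphi|\leq R\},
\]
where $C,\alpha>0$ depend only on $D$, $md$ and the norm.
\end{lem}

\begin{proof}
By \cite{KT}, a polynomial $f$ of bounded degree satisfies
\[
|\{b\in O:|f(b)|\leq\rho\}|\leq C\big(\rho/\sup\nolimits_O|f|\big)^\alpha|O|
\]
on every ball $O$. Suppose that $\sup_{B^m}|f|>R$, and split $\{|f|\leq R\}$ into maximal balls $O$. On the next larger ball the supremum exceeds $R$. By rescaling and the equivalence of norms on polynomials, $\sup_O|f|\geq cR$. Hence $|\{|f|\leq\rho\}|\leq C(\rho/R)^\alpha|\{|f|\leq R\}|$. Apply this to $f(b)=\varphi(bz)$ and integrate over the invariant set where $\sup_b|\varphi(bz)|>R$.
\end{proof}

We shall also need the following fact, proved in the Appendix.

\begin{lem}\label{lem-closed}
A closed subgroup $L$ of $S^1$ contains a largest algebraic subgroup $M$ of $N$, and $L/M$ is compact.
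\end{lem}

\subsection{A linear model and last passage values}

Let $\fm$ be contracting. Choose weight vectors $x_1,\dots,x_k$ that form a basis of $\fn$ modulo $\fm$, in such a way that each $\fm+\langle x_1,\dots,x_i\rangle$ is a subalgebra. Then $y=\exp(z_kx_k)\cdots\exp(z_1x_1)o$ defines polynomial coordinates on $Y$ in which $T$ is diagonal. In particular $o$ is the only point fixed by $T$.

Let $E^*$ be the finite-dimensional span of the $S$-translates of $1,z_1,\dots,z_k$, and let $(\pi,E)$ be the dual representation. Evaluation gives a proper equivariant embedding $\Psi:Y\to E$ whose image spans $E$. We have $E=\Qp\Psi(o)\oplus W$, where $W$, the annihilator of $1$, is $S$-invariant. The weights of $W$ are non-empty sums of weights of $\fn/\fm$, so they are non-zero.

We use the maximum norm in a weight basis containing $\Psi(o)$. The weight projections $\Pi_\gamma$ belong to $\operatorname{span}\pi(T)$, and
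\[
\Pi_0\Psi(y)=\Psi(o)\qquad\text{for all }y\in Y.
\]
The algebra $\cA=\operatorname{span}\pi(N)=\pi(U)$ is the sum of the scalars and of an ideal $\cI$ with $\cI^{\dim E}=0$. Call $(\gamma_1,\dots,\gamma_n)$ an \emph{$E$-chain} if
\[
\Pi_{\gamma_1}\cA\,\Pi_{\gamma_2}\cdots\cA\,\Pi_{\gamma_n}\neq0.
\]
Its \emph{blocks} are its maximal runs of equal terms.

\begin{lem}\label{lem-chains}
An $E$-chain remains one if terms are deleted or repeated. It has at most $\dim E$ blocks, and only the last block can be zero. Every $E$-chain is an $\fm$-chain, and every $\fm$-chain is a sum of $E$-chains. If $\fm$ is admissible, $\cK_n(\fm)$ is generated by the finitely many neutral $E$-chains of length $n$.
\end{lem}

The proof is in the Appendix. Now let $\fm\neq\fn$. The \emph{value} of a chain $(\gamma_{i+1},\dots,\gamma_j)$ on the time interval $(i,j]$ is $\sum_m\gamma_m(Z_m-Z_{m-1})$. Let $\ell(i,j)$ be the largest value of an $E$-chain without zero terms. Put $\ell(i,i)=0$ and $\ell_n=\ell(0,n)$. Clearly $\ell_j\leq\ell_i+\ell(i,j)$.

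\begin{lem}\label{lem-norm}
\leavevmode
\begin{enumerate}
\item $\|\pi(s_i^{-1}s_j)|_W\|\leq Cp^{\ell(i,j)}$. Consequently
\[
|\Psi(s_i^{-1}s_{j+1}o)-\Psi(s_i^{-1}s_jo)|\leq Cp^{\ell(i,j)}.
\]
\item Write $s_n=w_1\cdots w_m$, grouping the increments according to the blocks of a chain that realizes $\ell_n$. Then for every $y\in Y$
\[
\sup_{b\in B^m}|\Psi(w_1b_1\cdots w_mb_my)|\geq cp^{\ell_n}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
1. Write $\pi(g_m)=\sum_\gamma\gamma(t_m)\Pi_\gamma(1+A_m)$, with $t_m\in T$ and $A_m$ bounded in $\cI$, and expand the product on $W$. A non-zero term corresponds to an $E$-chain without zeros and contains fewer than $\dim E$ factors $A_m$. The ultrametric inequality concludes.

2. Let $\gamma_1,\dots,\gamma_m$ be the weights of the blocks and put $\gamma_{m+1}=0$. Since $\cA\Psi(o)=E$, we can choose $A_i\in\cI^{d_i}$, where $\cI^0=\cA$, such that
\[
\zeta=\Pi_{\gamma_1}A_1\cdots\Pi_{\gamma_m}A_m\Psi(o)\neq0,
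\]
and we do so with $\sum d_i$ maximal. If $t_i$ is the $T$-component of $w_i$, then $\Pi_{\gamma_i}\pi(w_i)\Pi_{\gamma_i}=\gamma_i(t_i)\Pi_{\gamma_i}(1+A_i')$ with $A_i'\in\cI$. By maximality the $A_i'$ contribute nothing when inserted in $\zeta$. With $O_i=\Pi_{\gamma_i}A_i\Pi_{\gamma_{i+1}}$ we therefore get
\[
\Pi_{\gamma_1}\pi(w_1)O_1\cdots\pi(w_m)O_m\Psi(y)=\gamma_1(t_1)\cdots\gamma_m(t_m)\,\zeta .
\]
The right side has norm $p^{\ell_n}|\zeta|$. By \eqref{eq-span} each $O_i$ is a fixed linear combination of elements of $\pi(B)$, and only finitely many sequences $(\gamma_i)$ occur.
\end{proof}

We say that a path \emph{converges to} $y\in Y$ if $s_no\to y$ for every choice of lifts. By point 1, a path converges as soon as $\ell_n\to-\infty$.

Suppose finally that $\fm$ is admissible for $v$. Define $\ell^\circ$ like $\ell$, using only neutral chains, with $\max\emptyset=-\infty$. Choose $c_0,C_0>0$ such that the weights of $W$ satisfy $2|\gamma|\leq C_0$ and the non-neutral ones satisfy $\gamma(v)\leq-2c_0$. Then
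\begin{equation}\label{eq-neutral}
\ell(i,j)\leq\max\{\ell^\circ(i,j),-c_0(j-i)\}+\Delta(i,j)\dim E,
\end{equation}
where
\[
\Delta(i,j)=\max_{i\leq i'\leq j'\leq j}\big(C_0|\bZ_{j'}-\bZ_{i'}|-c_0(j'-i')\big).
\]
Indeed, if a chain has a neutral block, delete the other blocks and stretch the neutral ones over the gaps. Each deletion costs at most $\Delta(i,j)$. If it has no neutral block, the bound is immediate.

\section{Minimal harmonic functions}

\subsection{Periods}

A \emph{period} of $h$ is an element $s\in S$ such that $h(s\,\cdot)$ is proportional to $h$. A kernel $h$ is called \emph{convergent} if the path converges to $o$ in $Y$, $Q^h$-almost surely.

\begin{thm}\label{thm-periods}
Every minimal positive harmonic function has a translate $h$ which is a convergent kernel of some type $(e,\fm)$. The group of periods of $h$ is $TM$, and $Z_n/n\to v(e)$ almost surely under $Q^h$.
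\end{thm}

\begin{proof}
Let $h$ be minimal and let $H$ be its group of periods, which is closed. The subgroup $L=H\cap S^1$ is a union of compact groups, so it fixes $h$. Let $M\subseteq L$ be given by Lemma \ref{lem-closed}; it is normal in $H$. Let $d\xi$ be the $S$-invariant measure on $S/M$, and put
\[
\omega_x(d\xi)=h(\xi^{-1}x)\,d\xi,\qquad\text{so that}\qquad\omega_{sx}=s\,\omega_x .
\]
Take any non-empty compact open $K_0\subset S^1/M$ that is right $L$-invariant, and set $\bar h(x)=\omega_x(K_0)$. Two translates $h(\xi^{-1}\cdot)$ are proportional only if their indices lie in the same coset of $H$. Thus, $Q^{\bar h}$-almost surely,
\begin{equation}\label{eq-conc}
\omega_{X_n}(K)=o(\bar h(X_n))\quad\text{for every compact $K$ disjoint from }K_0H.
\end{equation}
The set $K_0H$ is open and closed, and it meets $S^1/M$ in $K_0$. Fix a path satisfying \eqref{eq-conc}, with arbitrary lifts, and write $g^{(n)}=s_ngs_n^{-1}$.

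\smallskip
\emph{Step 1: for each $g\in S$, the set $g^{(n)}K_0$ meets $K_0H$ for all large $n$.}
By Chevalley's theorem, the unipotent group $M$ is the stabilizer of a vector $w$ in an algebraic representation of $S$. Unipotent orbits are closed and $T^1$ is compact, so $\varphi(\xi)=\xi w$ is proper on $S^1/M$. Hence, for each fixed $R$, the subset $\{|\varphi|\leq R\}$ of $S^1/M$ has $\omega_{X_n}$-measure at most $(1+o(1))\bar h(X_n)$.

The action $\xi\mapsto b^{(n)}\xi$ of $B$ preserves $\omega_{X_n}$. Apply Lemma \ref{lem-good} with $\rho=\sup_{K_0}|\varphi|$ and a fixed large $R$. For large $n$ we obtain $\Omega_n\subseteq K_0$ of measure at least $\bar h(X_n)/2$, on which $\sup_b|\varphi(b^{(n)}\xi)|\leq R$. By \eqref{eq-span}, $|\varphi|\leq C_gR$ on $g^{(n)}\Omega_n$. These sets therefore lie in a fixed compact subset of $gS^1/M$. By Harnack's inequality
\begin{equation}\label{eq-move}
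\omega_{X_n}(g^{(n)}\Omega)=\omega_{s_ng^{-1}f_n}(\Omega)\geq c_g\,\omega_{X_n}(\Omega)
\end{equation}
for every Borel set $\Omega$. The claim now follows from \eqref{eq-conc}.

\smallskip
\emph{Step 2: after a translation, $\fm=\log M$ is contracting and $H\subseteq TM$.}
Step 1 gives $a(H)=\ZZ^r$. The normalizer of $M$ is algebraic and contains $H$, so it maps onto $T$ and contains a conjugate of $T$. Translating $h$, we may assume that $T$ normalizes $M$.

Take a complete flag of $S$-invariant ideals $\fn_i=\fn_{i-1}\oplus\Qp x_i$, where $x_i$ has weight $\beta_i$, and let $N_i=\exp\fn_i$. The weights of $\fn/\fm$ are the $\beta_i$ with $x_i\notin\fm+\fn_{i-1}$. For such an $i$, the map $z\mapsto\exp(zx_i)$ from $\Qp$ to $S^1/MN_{i-1}$ is proper. Modulo $N_{i-1}$, conjugation by $s$ multiplies $|z|$ by $p^{\beta_i(a(s))}$. Step 1, applied to $g=\exp(zx_i)$, gives $k^{-1}g^{(n)}k\in k^{-1}k'M$ with $k,k'$ in a fixed compact subset of $S^1$. Hence $\limsup_n|z|p^{\beta_i(Z_n)}\leq C$ with $C$ independent of $z$. That is,
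\begin{equation}\label{eq-contr}
\beta(Z_n)\to-\infty\qquad\text{for every weight $\beta$ of }\fn/\fm .
\end{equation}
So $\fm$ is contracting.

Let $N'$ be the normalizer of $M$ in $N$. Then $H/M\subseteq T\ltimes(N'/M)$, and some $\eta\in H$ contracts $N'/M$ by conjugation. The compact group $(H\cap N)/M$ is normalized by $\eta$, hence trivial. Thus $H/M$ is Abelian. As $\eta$ has no eigenvalue $1$ on the Lie algebra of $N'/M$, a translation by an element of $N'$ brings $\eta M$ into $T$, and its centralizer is then $T$. This gives $H\subseteq TM$.

\smallskip
\emph{Step 3: $H=TM$, and the path converges.}
Identify $S/M$ with $Y\times T$, and take $K_0=K\times T^1$ with $K\subseteq Y$ compact and open. Let $(y_\infty,t_\infty)\in K_0$ index the minimal component chosen by the path. Almost surely, on each compact subset of $Y\times T^1$, the measures $\omega_{X_n}/\bar h(X_n)$ concentrate on $\{y_\infty\}\times t_\infty(H\cap T^1)$.

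Apply Lemma \ref{lem-good} to $\varphi(y,t)=\Psi(y)-\Psi(y_\infty)$, with $R$ small and $\rho$ much smaller. We obtain sets $\Omega_n\subseteq K_0$ of measure $(1-o(1))\bar h(X_n)$ such that
\[
\pi(s_n)A\pi(s_n)^{-1}\Psi(y)\to\Psi(y_\infty)
\]
uniformly in $(y,t)\in\Omega_n$ and $A\in\pi(B)$. The convergence extends to each fixed $A\in\operatorname{span}\pi(B)$ that acts as $1$ on $E/W$. The choice $A=\Pi_0$ gives $s_no\to y_\infty$. The choice $A=\pi(g)$ shows that the projection of $g^{(n)}\Omega_n$ to $Y$ shrinks to $y_\infty$.

For $g\in T^1$, inequality \eqref{eq-move} then places a fixed fraction of the mass arbitrarily near $\{y_\infty\}\times gt_\infty(H\cap T^1)$. Therefore $g\in H$. Since $a(H)=\ZZ^r$, we get $H=TM$.

\smallskip
\emph{Step 4: the exponential.}
Define a character $\chi$ of $S$ by \eqref{eq-kernel}. Up to a constant, $\bar h(x)=\int_Kh_y(x)\,dy$. For fixed $g\in S$ and $x\in X$, Step 3 and Harnack's inequality give
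\[
\bar h(s_ngx)=\chi(g)\int_{(g^{(n)})^{-1}K}h_y(s_nx)\,dy\geq(1-o(1))\chi(g)\bar h(s_nx).
\]
Every limit point $e$ of $\bar h(s_n\,\cdot)/\bar h(s_nx_0)$ is therefore harmonic and satisfies $e(gx)\geq\chi(g)e(x)$. Using $g^{-1}$ we get equality. So the sequence converges to the harmonic exponential $e$ of character $\chi$.

It follows that the conditional means of the bounded increments of $Z_n+\psi(f_n)$ tend to $v(e)$. Hence $Z_n/n\to v(e)$, and $\fm$ is admissible by \eqref{eq-contr}. The almost sure statements pass from $Q^{\bar h}$ to almost every $Q^{h_y}$, and by translation to $Q^h$.
\end{proof}

\subsection{Existence and uniqueness of the kernels}

Fix $e\in\cE$ and an admissible $\fm$. If $\fm=\fn$, the only kernel is $e$ up to a scalar. We therefore assume $\fm\neq\fn$ until Theorem \ref{thm-kernel}.

\begin{lem}\label{lem-exist}
There is a kernel of type $(e,\fm)$.
\end{lem}

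\begin{proof}
On functions satisfying \eqref{eq-kernel}, $P$ acts as an irreducible matrix $\widetilde P$ with finite rows, indexed by the infinite set $TM\backslash X$. Such a matrix has a positive harmonic function as soon as the diagonal entries of its powers are bounded \cite{Pr}. Let $A=\mathrm{Stab}_S(x_0)\,o$. The diagonal entry of $\widetilde P^n$ at $x_0$ is the value at $o$ of the function
\[
y\mapsto\EE\big[J(s_n)^{-1};\ f_n=x_0,\ y\in s_nA\big].
\]
This function is constant on $A$, and its integral is at most the volume of $A$. Hence the entry is at most $1$.
\end{proof}

Let $h$ be any kernel, and put $\nu_x(dy)=h_y(x)\,dy/e(x)$. These Radon measures satisfy $\nu_{sx}=s\nu_x$ and are stationary for $\PP$. On pairs formed by a point $\xi\in Y$ and a path, define the $\sigma$-finite measure
\[
\sigma=\int_Y\delta_\xi\otimes Q^{h_\xi}\,\nu_{x_0}(d\xi),
\]
and put $y_n=s_n^{-1}\xi$. From the definition of $Q^{h_\xi}$, for a stopping time $t$ and $A\in\cF_t$ contained in $\{t<\infty\}$,
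\begin{equation}\label{eq-sigma}
\sigma(A,\ y_t\in K)=\EE[\nu_{f_t}(K);A].
\end{equation}
Let $Y_R=\{|\Psi|\leq p^R\}$ and $V(R)=\nu_{x_0}(Y_R)$. By Harnack's inequality, for $K=Y_R$ the quantity \eqref{eq-sigma} is comparable to $V(R)\PP(A)$.

\subsubsection{Growth and contraction}
For a level $\theta\geq0$, on which the constants may depend, set
\[
\tau=\min\{n:\ell_n>\theta\},\qquad D_R=\min\{n:\ell_n\leq-R\},\qquad q(R)=\PP(D_R<\tau).
\]
Let $\eta\in T$ contract $Y$. Repeating periodically a path from $x_0$ to $\eta x_0$ gives $\ell_n\leq C-cn$. So $q>0$ when $\theta$ is large, which we always assume.

Choose $u$ with $\gamma(u)\leq-2$ for all weights of $W$. If $|\bZ_n-nu/R|\leq\kappa R$ for all $n\leq R^2$, then $\ell_n\leq-2n/R+C\kappa R$ for these $n$. Take $\kappa$ small. By the invariance principle, for large integers $R$ and any starting point,
\begin{equation}\label{eq-block}
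\PP\big(\max_{n\leq R^2}\ell_n\leq R,\ \ell_{R^2}\leq-R\big)\geq c.
\end{equation}
Using this at time $D_R$, together with the monotonicity of $q$, we obtain
\begin{equation}\label{eq-doubling}
q(2R)\geq cq(R)\qquad(R\geq1).
\end{equation}

If $t<\tau$ and $\ell_t\leq-R$, Lemma \ref{lem-norm} shows that $s_t$ maps $Y_R$ into the compact set $K^*=Y_{\theta+C}$. Hence, for every $A\in\cF_t$ on which this happens,
\begin{equation}\label{eq-lower}
\sigma(A,\ \xi\in K^*)\geq cV(R)\PP(A).
\end{equation}
In particular
\begin{equation}\label{eq-growth}
V(R)\leq C/q(R)\leq CR^C\qquad(R\geq1).
\end{equation}

If $\xi$ lies in a compact set $K$, then $y_n\in Y_{Cn}$. So $\sigma(A,\ \xi\in K)\leq Cn^C\PP(A)$ for $A\in\cF_n$. By Lemma \ref{lem-walk} and the Borel--Cantelli lemma, $\sigma$-almost everywhere
\begin{equation}\label{eq-regular}
|\bZ_j-\bZ_i|\leq\sqrt{j-i}\,\log j\qquad\text{for all large $j$ and all }i<j.
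\end{equation}

\begin{prop}\label{prop-contr}
For every kernel $h$, almost surely under $Q^h$, we have $Z_n/n\to v$ and $\ell_n\to-\infty$. In particular the path converges in $Y$.
\end{prop}

\begin{proof}
By translation it is enough to argue $\sigma$-almost everywhere. The first claim follows from \eqref{eq-regular}.

Fix $n$ and values of $Z_1,\dots,Z_n$ for which $\tau=n$. Choose a chain realizing $\ell_n$, with $m$ blocks. Let $B^m$ act by multiplying on the right the last increment of each block, leaving the other increments, the $f_j$ and $y_n$ unchanged. By \eqref{eq-sigma} this preserves the $\sigma$-distribution of these variables. Apply Lemmas \ref{lem-good} and \ref{lem-norm} to $\varphi=\Psi(s_ny_n)=\Psi(\xi)$, and sum over $n$ and the values of $Z$. For compact $K$ and large $\theta$ we get
\[
\sigma(\xi\in K,\ \sup\nolimits_n\ell_n>\theta)\leq C_K\,p^{-\alpha\theta}V(\theta),
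\]
with $C_K$ independent of $\theta$. Since $V$ grows polynomially, $\sup_n\ell_n<\infty$ almost everywhere.

Let $t>0$ and let $\gamma$ be the last weight of a chain realizing $\ell_n$. By irreducibility and Harnack's inequality, $\gamma(Z)$ increases by $t$ within a bounded number of further steps, with conditional probability bounded below. Hence $\limsup\ell_n>-\infty$ would almost surely imply $\sup\ell_n=\infty$.
\end{proof}

\subsubsection{Convergent kernels}
Let $t_R=\min\{n:n\geq R^2\text{ or }|\bZ_n|\geq R\}$, and let $A_R^\varepsilon$ be the event that $D_{\varepsilon R}\leq t_R$ and $D_{\varepsilon R}<\tau$.

\begin{lem}\label{lem-sep}
Let $h$ be a convergent kernel. Then $\sigma$-almost everywhere, for large $n$,
\begin{equation}\label{eq-size}
\log_p|\Psi(y_n)|\leq\sup\nolimits_m\ell_m+C(|\bZ_n|+\log^2n).
\end{equation}
For every sufficiently large $\theta$ there is $\varepsilon>0$ such that, for large $R$,
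\[
V(R)\geq c/q(R),\qquad\PP(t_R<\tau)\leq Cq(R),\qquad\PP(A_R^\varepsilon)\geq cq(R).
\]
\end{lem}

\begin{proof}
We have $y_n=\lim_ms_n^{-1}s_mo$. By Lemma \ref{lem-norm} it suffices to bound the value of a chain on $(n,m]$ uniformly in $m$. Let $(n,n']$ be the part of the chain before its first neutral term, with $n'=m$ if there is none. By \eqref{eq-regular}, its value is at most $C\sqrt{n'-n}\log n'-2c_0(n'-n)$. The remaining part can be extended to $(0,m]$ by repeating its first term, which is neutral. Its value is therefore at most $\ell_m+C|\bZ_n|+C\sqrt{n'-n}\log n'$. Maximizing over $n'$ gives \eqref{eq-size}.

Take $\theta$ such that $\sigma(\xi\in Y_0,\ \tau=\infty)>0$, and put $\bar q(R)=\PP(t_R<\tau)$. By \eqref{eq-size} and \eqref{eq-sigma}, for large $R$,
\begin{equation}\label{eq-qV}
c\leq\sigma(t_R<\tau,\ y_{t_R}\in Y_{CR})\leq CV(CR)\,\bar q(R).
\end{equation}
With \eqref{eq-growth} and \eqref{eq-doubling} this gives $\bar q\geq cq$.

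Given $\cF_{t_R}$, the probability that $t_{2R}<t_R+\varepsilon R^2$ is at most $C\exp(-c/\varepsilon)$. For large $R$, the $\varepsilon R^2$ steps after $t_R$ contain at least $c/\varepsilon$ disjoint intervals of length $\lceil3\varepsilon R\rceil^2$. By \eqref{eq-block}, on each of them $\ell(\cdot,\cdot)\leq-3\varepsilon R$ with conditional probability at least $c$. If this occurs before $\tau$, then $\ell_n$ falls below $\theta-3\varepsilon R\leq-2\varepsilon R$. Hence
\begin{equation}\label{eq-rec}
\bar q(2R)\leq\PP(A^\varepsilon_{2R})+\delta(\varepsilon)\bar q(R)\qquad(R\geq R_\varepsilon),
\end{equation}
where $\delta(\varepsilon)\to0$ as $\varepsilon\to0$.

Now $\PP(A^\varepsilon_{2R})\leq q(2\varepsilon R)\leq C_\varepsilon q(2R)$. For small $\varepsilon$ we get $(\bar q/q)(2R)\leq C_\varepsilon+\frac12(\bar q/q)(R)$, so $\bar q\leq Cq$. The lower bound on $V$ follows from \eqref{eq-qV} and \eqref{eq-doubling}. Finally, as $\bar q$ is comparable to $q$, inequality \eqref{eq-rec} with a smaller $\varepsilon$ gives the last assertion.
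\end{proof}

\begin{prop}\label{prop-unique}
Two convergent kernels of the same type are proportional.
\end{prop}

\begin{proof}
Suppose that $h\neq h'$ and $h(x_0)=h'(x_0)$. Their greatest harmonic minorant satisfies \eqref{eq-kernel}. Subtracting it, we obtain two convergent kernels with singular representing measures, which we again call $h$ and $h'$.

Let $\sigma,\sigma'$ be the associated measures. Under both, $\xi$ is the limit of the path. The ratio $h'_\xi(X_n)/h_\xi(X_n)$ tends to $0$ under $\sigma$ and to $\infty$ under $\sigma'$. So their marginals on the compact space of paths from $x_0$ are singular.

Take $\theta$ large enough for both kernels, and let $Q$ be a weak limit point of $\PP(\,\cdot\mid D_R<\tau)$ as $R\to\infty$. Let $A$ be a cylinder. For large $R$, \eqref{eq-lower} and Lemma \ref{lem-sep} give
\[
\sigma(A,\ \xi\in K^*)\geq cV(R)\,\PP(A,\ D_R<\tau)\geq c\,\PP(A\mid D_R<\tau),
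\]
and the same holds for $\sigma'$. Both marginals therefore dominate $cQ$, a contradiction.
\end{proof}

\subsubsection{Arbitrary kernels}
Objects attached to a second subalgebra $\fm'$ carry a prime.

\begin{thm}\label{thm-kernel}
Let $\fm$ be admissible for $v(e)$. Up to a scalar there is exactly one kernel $h$ of type $(e,\fm)$, and it is convergent. Moreover there are an admissible $\fm'\subseteq\fm$ and a minimal kernel $h'$ of type $(e,\fm')$ such that
\begin{equation}\label{eq-fibre}
h=\int_{M/M'}h'_y\,dy .
\end{equation}
\end{thm}

\begin{proof}
Existence is Lemma \ref{lem-exist}. Let $h$ be any kernel. By Proposition \ref{prop-contr}, under almost every minimal component of $h$ we have $Z_n/n\to v$, and the path converges to a constant point of $Y$. This is also clear when $\fm=\fn$. By Theorem \ref{thm-periods} the component is a translate of a convergent kernel $h'$ of some type $(e',\fm')$. The drift gives $e'=e$. The limit in $Y$ under $Q^{h'}$ is fixed by $TM'$, so it is $o$, and $\fm'\subseteq\fm$. By Proposition \ref{prop-unique}, $\fm'$ determines $h'$ up to a scalar.

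The subalgebra $\fm'$ is read off from the periods, and is an $S$-invariant Borel function of the component. Disintegrate the representing measure of $h$ over it. By the uniqueness of representing measures, almost every piece satisfies \eqref{eq-kernel}; it suffices to check this on a countable dense subgroup of $TM$. We show that each piece has the form \eqref{eq-fibre}. Such a function is convergent, because $M/M'$ is the fibre of $Y'\to Y$ over $o$. Then $h$ is convergent too, and Proposition \ref{prop-unique} finishes the proof.

A piece can be written $\int_{Y'}h'_y\,\lambda(dy)$ with $\lambda$ a Radon measure, and \eqref{eq-kernel} means that
\[
\lambda(gA)=J'(g)J(g)^{-1}\lambda(A)\qquad(g\in TM).
\]
We claim that every non-zero Radon measure with this property charges the fibre $Mo'$. Applied to the restriction of $\lambda$ to the complement of the fibre, this shows that $\lambda$ is an $M$-invariant measure on $Mo'$, as required.

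Choose the coordinates on $Y'$ so that the first ones, denoted by $z$, correspond to $\fm/\fm'$. The map $m\mapsto z(my)$ is a submersion at $m=1$, $y=o'$. So there is a compact open subgroup $M_0\subseteq M$ such that, for all $y$ near $o'$, this map sends the Haar probability of $M_0$ to a measure of density at most $C$.

Let $\eta\in T$ contract $Y'$, and put $\delta=J'(\eta)/J(\eta)$. Take a compact $K$ with $\lambda(K)>0$, and let $K_j=\eta^jK$. The set $z(K_j)$ has volume at most $C\delta^j$. Thus for large $j$
\[
\delta^j\lambda(K)=\lambda(K_j)=\int|\{m\in M_0:my\in K_j\}|\,\lambda(dy)\leq C\delta^j\lambda(M_0K_j).
\]
The sets $M_0K_j$ shrink to $M_0o'$, whence $\lambda(M_0o')>0$.
\end{proof}

\subsection{Characterization of the minimal kernels}

\begin{thm}\label{thm-minimal}
The kernel $h$ of type $(e,\fm)$ is minimal if and only if $\fm$ is primitive for $v(e)$.
\end{thm}

\begin{proof}
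1. \emph{Suppose that an admissible $\fm'\subsetneq\fm$ has the same cones as $\fm$.} We show that $\ell'_n\to-\infty$ almost everywhere for $\sigma$, where $\sigma=\PP$ if $\fm=\fn$. The path then converges in $Y'$. If $h$ were minimal, the limit would be a constant fixed by $TM$, and $Y'$ has no such point.

By \eqref{eq-regular}, $\Delta'(0,n)=O(\log^2n)$. In view of \eqref{eq-neutral}, it suffices to prove that $(\ell')^\circ_n\leq-cn^{1/4}$ for large $n$. There is nothing to prove if $\cK_1(\fm)=\{0\}$, so assume the contrary.

We first treat $\ell^\circ$. Fix a large $\theta$ and a power $n$ of $2$. Let $\Gamma_n$ be the event that $\tau>4n$ and $\ell^\circ_m>-m^{1/4}$ for some $m\in[n,2n]$. At the first such $m$, let $\gamma$ be the last weight of an optimal neutral chain. On $\Gamma_n$, the process $\gamma(Z)$ rises by at most $\theta+(2n)^{1/4}$ during the next $2n$ steps. Since $t_{\sqrt n}\leq n$, Lemmas \ref{lem-walk} and \ref{lem-sep} give
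\[
\PP(\Gamma_n)\leq C\,\PP(\tau>n)\,n^{-1/8}\leq Cq(\sqrt n)\,n^{-1/8}.
\]
By \eqref{eq-sigma}, \eqref{eq-growth} and \eqref{eq-doubling},
\[
\sigma\big(\Gamma_n,\ y_{4n}\in Y_{C\sqrt n\log n}\big)\leq C(\log n)^Cn^{-1/8},
\]
which is summable over the powers of $2$. The condition on $y_{4n}$ holds for large $n$, by \eqref{eq-size} and \eqref{eq-regular}. Letting $\theta\to\infty$, we conclude that almost everywhere $\ell^\circ_n\leq-n^{1/4}$ for all large $n$.

Now take a neutral $E'$-chain without zeros on $(0,n]$, and keep one term from each block. The result is one of finitely many sequences. By hypothesis each of them is a fixed positive combination of neutral $E$-chains. At least one of these $E$-chains has a non-zero last term, hence no zero term. Stretch them back over the original blocks. All have value at most $\sup_m\ell_m$, and this one has value at most $\ell^\circ_n$. Thus $(\ell')^\circ_n\leq C\sup_m\ell_m-cn^{1/4}$ for large $n$, as required.

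\smallskip
2. \emph{Suppose that $h$ is not minimal.} Then \eqref{eq-fibre} holds with $\fm'\subsetneq\fm$, and Proposition \ref{prop-contr}, applied to $h'$, gives
\begin{equation}\label{eq-bounded}
\sup\nolimits_n\ell'_n<\infty\qquad\sigma\text{-almost everywhere}.
\end{equation}
We show that $\fm$ and $\fm'$ have the same cones. If $\fm=\fn$, then $\sigma=\PP$, under which $\gamma(Z_n)$ is unbounded above for every neutral $\gamma\neq0$. So $W'$ has no neutral weight, and all the cones are trivial.

Let $\fm\neq\fn$. Every $\fm$-chain is an $\fm'$-chain. Suppose that a neutral $E'$-chain $(\gamma'_1,\dots,\gamma'_m)$ lies outside the polyhedral cone $\cK_m(\fm)$. By separation and scaling there are $u_1,\dots,u_m\in\RR^r$ such that
\[
\sum_j\gamma_j(u_j)\leq0\ \text{ on }\cK_m(\fm),\qquad\sum_j\gamma'_j(u_j)\geq2+2|\gamma'_1|.
\]
Take $\theta$ and $\varepsilon$ as in Lemma \ref{lem-sep}, a small $\kappa>0$ and a large integer $R$. Put $t=D_{\varepsilon R}$. Consider the broken line that moves with velocity $u_j/R$ during the $j$-th of $m$ consecutive intervals of length $R^2$. Let $A$ be the event that $A_R^\varepsilon$ occurs and that $\bZ_{t+\cdot}-\bZ_t$ stays within $\kappa R$ of this line. By the invariance principle, $\PP(A)\geq cq(R)$.

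Take a neutral $E$-chain on $(t,n]$, where $n\leq t+mR^2$, and complete it with zeros. Its value on the broken line is $R$ times the average of $\sum_j\gamma_j(u_j)$ over all ways of choosing one term $\gamma_j$ from each interval. This is non-positive, since subsequences of chains are chains. Hence, on $A$ and for large $R$, both $\ell^\circ(t,n)$ and $\Delta(t,n)$ are at most $C\kappa R$. For small $\kappa$, \eqref{eq-neutral} gives $\ell_n\leq-\varepsilon R/2$ throughout $[t,t+mR^2]$. By \eqref{eq-lower} and Lemma \ref{lem-sep},
\[
\sigma(A,\ \xi\in K^*)\geq cV(\varepsilon R/2)\,q(R)\geq c .
\]
On the other hand, use $\gamma'_1$ up to time $t$ and then $\gamma'_j$ on the $j$-th interval. On $A$ we have $|\bZ_t|\leq2R$, so this chain has value at least $2R-C\kappa R\geq R$. Thus $\sigma(\xi\in K^*,\ \sup_n\ell'_n\geq R)\geq c$ for all large $R$. As $\sigma(\xi\in K^*)$ is finite, this contradicts \eqref{eq-bounded}.
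\end{proof}

\begin{proof}[Proof of the theorem of Section 1]
Point 1 is Theorem \ref{thm-kernel}. The list in point 2 comes from Theorems \ref{thm-periods} and \ref{thm-minimal}. Since the kernels are convergent, the group of periods of $h^{e,\fm}_y$ is the stabilizer of $y$. This group determines $\fm$ and $y$, and the multiplier in \eqref{eq-kernel} then determines $e$.

For point 3, fix the signs of the weights of $\fn$ at $v$. Let $\fm_1,\fm_2$ be admissible with the same cones. If the weights of $\fn/\fm_1$ are negative at $u$, so are all non-zero elements of $\cK_1(\fm_1)=\cK_1(\fm_2)$. The weights of both quotients are then negative at $u+tv$ for large $t$. Hence $\fm_1\cap\fm_2$ is admissible.

As $N/(M_1\cap M_2)$ embeds in $Y_1\times Y_2$, the left ideal $U(\fm_1\cap\fm_2)$ is the annihilator of $1\otimes1$ in $U/U\fm_1\otimes U/U\fm_2$. By Leibniz's rule, every chain of the intersection is the sum of an $\fm_1$-chain and an $\fm_2$-chain. So the intersection has the same cones. A primitive subalgebra is therefore determined by its cones.

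Finally, the coordinates $z_i$ are polynomials on $\fn$ whose degrees are bounded in terms of $\dim N$. Hence $\dim E$ and the weights of $E$ range over a finite set as $\fm$ varies. By Lemma \ref{lem-chains}, only finitely many families of cones occur.
\end{proof}

\section*{Appendix: Proofs of the auxiliary lemmas}

\subsection*{Proof of Lemma \ref{lem-walk}}
Under $\PP$, the sequence $(f_n)$ is an irreducible finite Markov chain, and $Z$ is a Markov additive process over it with bounded increments. Its asymptotic mean and covariance are the gradient and the Hessian of $\log\Lambda$. The Poisson equation on $F$ gives $\psi$. Azuma's inequality and the martingale central limit theorem give points 1 and 2, except for non-degeneracy.

If the variance vanishes in a direction $\gamma$, then $\gamma(\bZ_n)$ is uniformly bounded over all paths. Closed paths force $\gamma(v)=0$, and $a(X)=\ZZ^r$ then forces $\gamma=0$. The same argument applies to $P/\Lambda(u)$ for every $u$, so $\log\Lambda$ is strictly convex. It is proper because every vector of $\ZZ^r$ is the displacement of a path from $x_0$ to $Sx_0$.

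For point 3 we may assume $t\leq n^{3/8}$. By optional stopping, $\gamma(\bZ)$ leaves $[-n^{3/8},t]$ at the lower end with probability at most $Ctn^{-3/8}$. By point 2 and the Markov property, it stays in this interval for $n$ steps with probability at most $C\exp(-cn^{1/4})$. \qed

\subsection*{Proof of Lemma \ref{lem-closed}}
In characteristic zero, two algebraic subgroups of a unipotent group generate an algebraic subgroup. So $M$ exists, and it is normal in $L$. Let $N'$ be its normalizer in $N$. Suppose that the closed subgroup $(L\cap N)/M$ of $N'/M$ contains an unbounded sequence $\exp x_j$. It then contains each $\exp(\Zp x_j)$, and hence the exponential of a limit of the lines $\Qp x_j$. This contradicts the maximality of $M$.

The image of $L$ in $T^1$ is an increasing union of images of compact subgroups. Increasing sequences of closed subgroups of $T^1$ are stationary. Therefore $L=L_0(L\cap N)$ with $L_0$ compact. \qed

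\subsection*{Proof of Lemma \ref{lem-chains}}
We have $\Pi_\gamma\cA\,\Pi_{\gamma'}=\pi(U_{\gamma-\gamma'})\Pi_{\gamma'}$. This gives the assertion on deleting and repeating terms. Each change of weight uses a factor in $\cI$, which bounds the number of blocks. Since $W$ is invariant, $\Pi_0\cA\,\Pi_\gamma=0$ for $\gamma\neq0$.

As $E=\pi(U)\Psi(o)$, a sequence is an $E$-chain exactly when $U_{\gamma_1-\gamma_2}\cdots U_{\gamma_n}$ does not annihilate $\Psi(o)$. It is then an $\fm$-chain. Conversely, $U/U\fm$ is the space of distributions on $Y$ supported at $o$, and polynomials in the coordinates separate its elements. So an element of $U$ outside $U\fm$ acts non-trivially on some $\Psi(o)^{\otimes j}$. Expanding by Leibniz's rule, a non-zero term exhibits an $\fm$-chain as a sum of $j$ $E$-chains. If $\fm$ is admissible, all weights of $E$ are non-positive at $v$, so the summands of a neutral chain are neutral. \qed

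\end{document}
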